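# Isospectral closed Einstein manifolds which are not locally isometric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Does the spectrum of a closed Einstein manifold determine its local geometry? We show that it does not, even if the spectra on differential forms of all degrees are given. We construct arbitrarily large families of closed, simply-connected, isospectral Einstein manifolds, no two of which have isometric open subsets. They include Sasaki–Einstein manifolds in every odd dimension $n\ge 9$ and Kähler–Einstein Fano manifolds from real dimension $14$ on. The method reverses the curvature of a circle bundle over some of the factors of its base.

## Introduction

Inverse spectral geometry asks which properties of a Riemannian manifold can be recovered from the eigenvalues of its Laplacian. Einstein metrics are a natural test case. They are real analytic and move in finite-dimensional families, so the spectrum has unusually little to determine. We call two closed manifolds *isospectral on all forms* if their Hodge Laplacians have the same spectrum in each degree, including degree zero. We call them *nowhere locally isometric* if no non-empty open subset of one is isometric to an open subset of the other.

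Many isospectral closed Einstein manifolds are known: flat tori [M], spherical space forms [I], hyperbolic manifolds [V] and nearly Kähler manifolds [Va]. In each of these pairs the two manifolds are locally isometric. Closed isospectral manifolds with different local geometry were found by Gordon [G] and Szabo [Sz], and simply-connected ones by Schueth [Sch], Sutton [Su] and An, Yu and Yu [AYY]. To our knowledge, no published pair of this kind is Einstein.

For manifolds with boundary more is known. The isospectral domains in Damek–Ricci spaces in [GS, Example 2.4] are Einstein and are not locally isometric. Gordon and Szabo also gave a pair with boundary in which only one metric is Einstein [GS, Example 2.6]. These constructions lose their force for closed Einstein manifolds, for a reason given in Proposition 1.6 below.

In this article we give a different construction, which yields the following examples. In each family the manifolds are closed, simply-connected, Einstein, isospectral on all forms, and pairwise nowhere locally isometric.

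(i) Pairs in dimension $9$ and in every dimension $n\ge 11$. In odd dimensions they can be taken to be Sasaki–Einstein.

(ii) For every $k\ge2$, a family of $2^{k-1}$ Sasaki–Einstein metrics on one manifold of dimension $4k+1$.

(iii) For every $l\ge1$, a family of $2^{2l-1}$ Kähler–Einstein Fano manifolds of real dimension $12l+2$.

The metrics in (ii) depend on $4k$ real parameters, and for an open dense set of parameters the spectra fail to determine the local geometry. In contrast, Wolpert [W1,2] showed that a generic flat torus and a generic hyperbolic surface are determined by their spectra within their moduli spaces. The examples in (iii) contrast with the theorem of Liu and Xu [LX] that the spectrum determines complex projective space among Kähler manifolds.

Patodi [P] proved that the spectra on functions, 1-forms and 2-forms determine whether a closed manifold is Einstein. Our examples show that these spectra, together with all the remaining ones, do not determine the Einstein metric even locally. Gordon and Szabo raised the further question whether a closed Einstein manifold can be isospectral on functions to a non-Einstein manifold. **We do not settle that question.** Proposition 1.6 shows only that the torus method with totally geodesic fibers cannot produce such a pair.

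Changing a sign on one summand of the base is the idea behind the maps $j_{a,b}$ of [G], [Sz] and [GS, Example 2.4], where the base is flat. Isospectral connections on line bundles were studied by Kuwabara [Ku] and by Gordon, Kirwin, Schueth and Webb [GKSW]. The Einstein metrics we use are those of Kobayashi [Ko] and of Koiso and Sakane [KS]. The new steps are to reverse the sign over Kähler–Einstein factors having no anti-holomorphic symmetry, and to replace the missing symmetry by an operator built from the Kähler identities.

## Section 1. Technique for constructing isospectral circle bundles with different local geometry

**1.1 Background and Notation.** Let $(B_i,g_i,J_i)$, $1\le i\le k$, be closed connected Kähler manifolds with Kähler forms $\omega_i$. Write $\bar B_i$ for $B_i$ with the complex structure $-J_i$, and set $B=B_1\times\dots\times B_k$.

Let $Q_i\to B_i$ be a principal $\mathbf R/2\pi\mathbf Z$-bundle with a connection of curvature $c_i\omega_i$, where $c_i$ is a non-zero real number. Reversing the circle action gives a bundle $Q_i^{-1}$ of curvature $-c_i\omega_i$. For $\epsilon\in\{\pm1\}^k$, let $P_\epsilon\to B$ be the tensor product of the pullbacks of the $Q_i^{\epsilon_i}$. Denote the generator of the circle action by $\xi$ and the connection form by $\theta_\epsilon$. Thus $\theta_\epsilon(\xi)=1$ and
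$$d\theta_\epsilon=\Omega_\epsilon:=\sum_i\epsilon_ic_i\omega_i .$$

We consider two kinds of closed Riemannian manifolds $M_\epsilon$. In both, $h$ and the $f_i$ are chosen independently of $\epsilon$.

(a) $M_\epsilon=P_\epsilon$, with the metric $h^2\theta_\epsilon^2+\sum f_i^2g_i$, where $h$ and the $f_i$ are positive constants.

(b) $M_\epsilon$ is the $S^2$-bundle over $B$ obtained from $[t_1,t_2]\times P_\epsilon$ by collapsing the circles at both ends. Its metric is
$$dt^2+h(t)^2\theta_\epsilon^2+\sum_i f_i(t)^2g_i ,$$
which we assume extends smoothly over the ends. This is a condition on $h$ and the $f_i$ alone.

Let $L_i$ be the Hermitian line bundle whose sections are the functions $u$ on $Q_i$ with $\xi u=\sqrt{-1}\,u$. Its connection has curvature $-\sqrt{-1}\,c_i\omega_i$. A complex form $\alpha$ on $P_\epsilon$ has *weight* $m\in\mathbf Z$ if $\mathcal L_\xi\alpha=\sqrt{-1}\,m\alpha$. Such a form can be written uniquely as $\beta+\theta_\epsilon\wedge\gamma$, where $\beta$ and $\gamma$ are forms on $B$ with values in $\bigotimes_i L_i^{\epsilon_im}$. If $D$ denotes the covariant exterior derivative, then
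$$d(\beta+\theta_\epsilon\wedge\gamma)=(D\beta+\Omega_\epsilon\wedge\gamma)+\theta_\epsilon\wedge(\sqrt{-1}\,m\beta-D\gamma).\tag{1.1}$$

**1.2 Theorem.** *In either case of Notation 1.1, the manifolds $M_\epsilon$, $\epsilon\in\{\pm1\}^k$, are isospectral on all forms.*

*Remark.* For functions the reason is simple. Complex conjugation shows that the Laplacians on sections of $L_i^m$ and $L_i^{-m}$ have the same spectrum, and one separates variables. For forms the terms in (1.1) couple the factors, and we need a complex-linear substitute for conjugation. The following lemma provides it.

**1.3 Lemma.** *Let $(X,\omega)$ be a closed Kähler manifold. Let $L$ be a Hermitian line bundle with a unitary connection of curvature $\sqrt{-1}\,\kappa\,\omega$, where $\kappa\in\mathbf R$ may be zero. Then there is a complex-linear, degree-preserving, $L^2$-isometric bijection $U$ from the smooth $L$-valued forms to the smooth $L^{-1}$-valued forms such that*
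$$UD=DU\qquad\text{and}\qquad U(\omega\wedge\alpha)=-\,\omega\wedge U\alpha .$$

*Proof.* Let $n=\dim_{\mathbf C}X$, write $D=\partial+\bar\partial$, and set $E=\sqrt{-1}\,\omega\wedge$. Let $\mathsf p$ and $\mathsf q$ act on $(p,q)$-forms as multiplication by $p$ and $q$. Braces denote anticommutators. The curvature hypothesis and the Kähler identities for bundle-valued forms [D, Chapter VII, §1] give
$$\partial^2=\bar\partial^2=0,\qquad \{\partial,\bar\partial\}=\kappa E,\qquad [E,\partial]=[E,\bar\partial]=0,$$
$$[E^*,\partial]=\bar\partial^*,\qquad [E^*,\bar\partial]=-\partial^*,\qquad [E^*,E]=n-\mathsf p-\mathsf q .\tag{1.2}$$
Put $\Delta'=\{\partial,\partial^*\}$ and $\Delta''=\{\bar\partial,\bar\partial^*\}$. Taking adjoints and using the Jacobi identity, we obtain
$$[\partial^*,E]=\bar\partial,\qquad[\bar\partial^*,E]=-\partial,\qquad\{\partial^*,\bar\partial\}=\{\bar\partial^*,\partial\}=0,$$
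$$\Delta''-\Delta'=\kappa(n-\mathsf p-\mathsf q).\tag{1.3}$$
The essential point is that all the coefficients in these relations are real.

By (1.2) and (1.3), $[\Delta'',\partial]=-\kappa\partial$, $[\Delta'',\bar\partial]=0$ and $[\Delta'',E]=-\kappa E$. Hence the self-adjoint elliptic operator
$$Z=\Delta''+\kappa\,\mathsf p$$
commutes with the *raising operators* $\partial,\bar\partial,E$. It also commutes with their adjoints, the *lowering operators*, and with $\mathsf p$ and $\mathsf q$. Each eigenspace of $Z$ is finite-dimensional and invariant under these eight operators.

Let $V$ be a non-zero subspace of an eigenspace of $Z$, invariant under all eight. Choose $0\ne v\in V$ of pure bidegree and of least total degree. The lowering operators annihilate $v$. Let $W$ be the *real* span of the vectors $x_1\cdots x_rv$, where $r\ge0$ and the $x_j$ are raising operators. Each of these vectors has pure bidegree, so $\mathsf p,\mathsf q,\Delta'$ and $\Delta''$ act on it by real scalars.

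By (1.2) and (1.3), the graded commutator of a lowering operator with a raising operator is a real linear combination of raising operators, lowering operators, $1,\mathsf p,\mathsf q,\Delta'$ and $\Delta''$. Induction on $r$ therefore shows that the lowering operators preserve $W$. For $w\in W$ we now have
$$\langle x_1\cdots x_rv,\,w\rangle=\langle v,\,x_r^*\cdots x_1^*w\rangle\in\mathbf R ,$$
because every element of $W$ is a real multiple of $v$ plus forms of higher degree. So the inner product is real on $W$, and $W$ is a real form of the invariant subspace $W+\sqrt{-1}\,W$.

The orthogonal complement of this subspace in $V$ is again invariant. Repeating the construction, we decompose every eigenspace of $Z$ into an orthogonal sum of such subspaces.

Let $R$ be the conjugate-linear $L^2$-isometry which is the identity on each of the real subspaces $W$. It commutes with $Z$, so it preserves smooth forms and is continuous in every Sobolev norm. It also commutes with $\partial,\bar\partial,E,\mathsf p$ and $\mathsf q$. Being conjugate-linear and commuting with $E$, it anticommutes with $\omega\wedge$.

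Complex conjugation $C$ carries $L$-valued forms to $L^{-1}$-valued forms and commutes with both $D$ and $\omega\wedge$. Thus $U=CR$ has the required properties. ∎

*Proof of Theorem 1.2.* It suffices to compare $M_\epsilon$ with $M_{\mathbf 1}$, where $\mathbf 1=(1,\dots,1)$. For $m\in\mathbf Z$, let $U_{i,m}$ be the identity if $\epsilon_i=1$, and the operator of Lemma 1.3 for $(B_i,L_i^m)$ if $\epsilon_i=-1$. The operator $U_m=\bigotimes_iU_{i,m}$ preserves the degree on each factor. It satisfies
$$U_mD=DU_m,\qquad U_m(\Omega_{\mathbf 1}\wedge\gamma)=\Omega_\epsilon\wedge U_m\gamma .\tag{1.4}$$

In case (a), let $\mathcal D_\epsilon$ be the span of the forms $\beta+\theta_\epsilon\wedge\gamma$ of all weights $m$ for which $\beta$ and $\gamma$ are products of smooth forms on the factors $B_i$. In case (b), let $\mathcal D_\epsilon$ be the span of these forms multiplied by $\psi(t)$ or by $\psi(t)\,dt$, with $\psi\in C_c^\infty(t_1,t_2)$. Define a bijection $U:\mathcal D_{\mathbf 1}\to\mathcal D_\epsilon$ by
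$$U(\beta+\theta_{\mathbf 1}\wedge\gamma)=U_m\beta+\theta_\epsilon\wedge U_m\gamma$$
in weight $m$, leaving the factors $\psi$ and $\psi\,dt$ unchanged. By (1.1) and (1.4), $U$ commutes with $d$.

Decompose forms according to their weight, their degree on each $B_i$, and the presence of $\theta_\epsilon$ and $dt$. This decomposition is orthogonal. On each summand the squared norm is the squared $L^2$-norm on $B$, multiplied by a constant in case (a) and integrated against a function of $t$ in case (b). Neither the constant nor the function depends on $\epsilon$. Hence $U$ extends to a degree-preserving unitary operator on $L^2$-forms.

For $\alpha,\alpha'\in\mathcal D_{\mathbf 1}$,
$$\langle d^*U\alpha,U\alpha'\rangle=\langle U\alpha,U d\alpha'\rangle=\langle Ud^*\alpha,U\alpha'\rangle .$$
So $d^*U\alpha=Ud^*\alpha$, and $U$ preserves the quadratic form $\|d\alpha\|^2+\|d^*\alpha\|^2$.

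It remains to note that $\mathcal D_\epsilon$ is dense in the domain of this form, which is the Sobolev space $H^1$. In case (a), this follows from Fourier expansion along the circles and approximation by products. In case (b), the same argument approximates every smooth form supported in $t_1<t<t_2$. Those forms are dense in $H^1$, by a logarithmic cutoff, because the two ends are submanifolds of codimension two. Thus $U$ intertwines the Hodge Laplacians. ∎

We next ask when the $M_\epsilon$ are isometric. As in [GGSWW] and [GS, Proposition 1.10], we use the conjugacy of maximal tori to reduce to bundle maps.

**1.4 Proposition.** *In the notation of 1.1, assume the following.*

(1) *Each $B_i$ is simply-connected, is irreducible as a Riemannian manifold, and has no non-zero Killing field.*

(2) *No $B_i$ is biholomorphic to any $\bar B_j$, the case $j=i$ included, or to any $B_j$ with $j\neq i$.*

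(3) *In case (b), $h$ attains its maximum at a single point $t_0$.*

*Then $M_\epsilon$ is isometric to $M_{\epsilon'}$ if and only if $\epsilon'=\pm\epsilon$.*

*Proof.* The bundle $P_{-\epsilon}$ is $P_\epsilon$ with the circle action reversed, so $M_{-\epsilon}$ is isometric to $M_\epsilon$.

For the converse, let $N_\epsilon\subset M_\epsilon$ be the set where $|\xi|$ is largest. It is all of $M_\epsilon$ in case (a) and the hypersurface $t=t_0$ in case (b). In both cases it is a manifold of type (a), and its base carries a product metric $g_B=\sum a_ig_i$ with constants $a_i>0$ independent of $\epsilon$.

We first show that the circle is a maximal torus in the isometry group of $M_\epsilon$. Let $Y$ be a Killing field commuting with $\xi$. Its flow preserves $|\xi|$, so $Y$ is tangent to $N_\epsilon$. There it projects to a Killing field of $g_B$, which vanishes by (1). Hence $Y=u\xi$ along $N_\epsilon$, and the Killing equation forces $u$ to be constant. A Killing field vanishing on a hypersurface vanishes identically, so $Y=u\xi$ on $M_\epsilon$ in case (b) as well.

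Now let $F:M_\epsilon\to M_{\epsilon'}$ be an isometry. Since maximal tori are conjugate, we may compose $F$ with an isometry of $M_{\epsilon'}$ and assume that $F_*\xi=\pm\xi$. Then $F$ carries $N_\epsilon$ to $N_{\epsilon'}$, and $F^*\theta_{\epsilon'}=\pm\theta_\epsilon$ there. It thus induces an isometry $\phi$ of $(B,g_B)$ with
$$\phi^*\Omega_{\epsilon'}=\pm\Omega_\epsilon .\tag{1.5}$$

By uniqueness of the de Rham decomposition, $\phi$ is a product of isometries
$$\phi_i:(B_i,a_ig_i)\to(B_{\sigma(i)},a_{\sigma(i)}g_{\sigma(i)})$$
for some permutation $\sigma$. By (1.5), $\phi_i^*\omega_{\sigma(i)}$ is a constant multiple of $\omega_i$. Hence $\phi_i^*J_{\sigma(i)}$ is a multiple of $J_i$, and so equals $\pm J_i$. Hypothesis (2) now shows that $\sigma$ is the identity and that every $\phi_i$ is holomorphic. Therefore $\phi_i^*\omega_i=\omega_i$, and (1.5) gives $\epsilon'=\pm\epsilon$. ∎

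**1.5 Corollary.** *Suppose in addition that the $M_\epsilon$ are simply-connected and Einstein. Then the $2^{k-1}$ manifolds $M_\epsilon$ with $\epsilon_1=1$ are isospectral on all forms and pairwise nowhere locally isometric.*

*Proof.* Einstein metrics are real analytic [B, Theorem 5.26]. An isometry between connected open subsets of complete, simply-connected, analytic Riemannian manifolds extends to a global isometry [KN, Chapter VI, Corollary 6.4]. Now apply Theorem 1.2 and Proposition 1.4. ∎

Before turning to examples, we explain why the earlier technique does not yield such families. The hypothesis below is that of [GS, Theorem 1.2], in the case of totally geodesic fibers and equivariant isometries.

**1.6 Proposition.** *Let $T$ be a torus, and let $M_1$ and $M_2$ be closed connected principal $T$-bundles with invariant metrics and totally geodesic fibers. Suppose that for every subtorus $K$ of codimension at most one there is a $T/K$-equivariant isometry $K\backslash M_1\to K\backslash M_2$. If $M_1$ is Einstein, then $M_2$ is locally isometric to $M_1$.*

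*Proof.* The metric on $M_i$ is determined by the base metric, a constant inner product on the Lie algebra $\mathfrak t$, and a connection with $\mathfrak t$-valued curvature $\Omega_i$. Let $\mu\in\mathfrak t^*$ be the differential of a primitive character, and apply the hypothesis to the kernel of that character. We find that $\mu$ has the same norm for both inner products, and that some isometry $\phi_\mu$ between the bases satisfies
$$\phi_\mu^*(\mu\circ\Omega_2)=\mu\circ\Omega_1 .$$
In particular, the two inner products agree.

Since $M_1$ is Einstein, $\Omega_1$ is harmonic [B, Theorem 9.61]. Hence so is $\Omega_2$. The isometries between the bases fall into finitely many connected components, and those in one component act identically on harmonic forms. For each component, the $\mu$ satisfying the displayed equation form a subspace of $\mathfrak t^*$. These finitely many subspaces contain all rational points, so one of them is $\mathfrak t^*$.

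Thus a single isometry $\phi$ satisfies $\phi^*\Omega_2=\Omega_1$. Torus connections with equal curvature are locally gauge equivalent, so $\phi$ lifts locally to an isometry. ∎

## Section 2. Sasaki–Einstein examples

We need Kähler–Einstein factors satisfying the hypotheses of Proposition 1.4.

**2.1 Notation.** Let $d\ge2$, and let $A=\{a_0,\dots,a_{d+2}\}$ be a set of distinct complex numbers. Put
$$B(A)=\Big\{[z]\in\mathbf{CP}^{d+2}:\ \sum z_j^2=\sum a_jz_j^2=0\Big\}.$$
This is a smooth, simply-connected manifold of complex dimension $d$. Its first Chern class is $(d-1)H$, where $H$ is the hyperplane class. If $d\ge3$, then $b_2=1$. If $d=2$, it is a quartic del Pezzo surface, which has $b_2=6$ and contains lines. Complex conjugation of the coordinates identifies $\overline{B(A)}$ with $B(\bar A)$.

Arezzo, Ghigi and Pirola [AGP] proved that every smooth intersection of two quadrics of dimension $d\geq 2$ admits a Kähler–Einstein metric; for $d=2$ see also [T]. We give $B(A)$ such a metric $g$, normalized by $\mathrm{Ric}=g$. Its Kähler form then represents $2\pi(d-1)H$.

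**2.2 Lemma.** (a) *If $B(A)$ is biholomorphic to $B(A')$, then some Möbius transformation carries $A$ to $A'$.*

(b) *The manifold $B(A)$ has no non-zero Killing field and is irreducible.*

*Proof.* A biholomorphism preserves the first Chern class, and hence the hyperplane bundle. A smooth complete intersection is embedded by the complete linear system of that bundle, so the map is the restriction of a projective transformation. This transformation carries the pencil of quadrics containing $B(A)$ to the pencil containing $B(A')$, and singular members to singular members. The singular members of the first pencil are the quadrics $\sum(a_j-a)z_j^2$ with $a\in A$. This proves (a).

An automorphism in the identity component fixes each singular member. It therefore fixes their vertices, which are the coordinate points, and so it is diagonal. It fixes at least three members of the pencil, hence all of them, including $\sum z_j^2=0$. Up to a common factor, its diagonal entries are thus $\pm1$. So the identity component is trivial. Killing fields on a closed Kähler manifold are holomorphic, so they all vanish.

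The de Rham factors of a closed simply-connected Kähler manifold are Kähler. If $d\ge3$, there is only one factor because $b_2=1$. If $d=2$, a non-trivial product would be $S^2\times S^2$, which has $b_2=2$. ∎

**2.3 Definition and Remarks.** Fix $d_1,\dots,d_k\ge2$. Call a tuple $(A_1,\dots,A_k)$ with $|A_i|=d_i+3$ *admissible* if no $A_i$ is Möbius equivalent to any $\bar A_j$, or to any $A_j$ with $j\ne i$. By Lemma 2.2, the manifolds $B_i=B(A_i)$ then satisfy hypotheses (1) and (2) of Proposition 1.4.

The admissible tuples contain an open dense subset of the connected space of all tuples. Indeed, if a tuple is not admissible, then a cross-ratio of four points of some $A_i$ equals either the conjugate of a cross-ratio from some $A_j$, or a cross-ratio from some $A_j$ with $j\ne i$. These are finitely many real algebraic equations. None holds identically: the first kind equates a non-constant holomorphic function with an anti-holomorphic one, and the second compares non-constant functions of different variables.

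**2.4 Theorem.** *Let $k\ge2$, $d_1=2$ and $d_2,\dots,d_k\ge2$, and set $N=\sum d_i$. Let $B_i=B(A_i)$ for an admissible tuple, and take all $c_i=1$. Give $M_\epsilon=P_\epsilon$ the metric*
$$g_\epsilon=\frac{\theta_\epsilon^2}{(N+1)^2}+\frac1{2N+2}\sum_i g_i .$$
*Then the $2^{k-1}$ manifolds $M_\epsilon$ with $\epsilon_1=1$ are closed, simply-connected Sasaki–Einstein manifolds of dimension $2N+1$. They are diffeomorphic, isospectral on all forms, and pairwise nowhere locally isometric.*

*Proof.* The bundles $Q_i$ exist because $[\omega_i]/2\pi=c_1(B_i)$ is integral.

The base metric $g^T=(2N+2)^{-1}\sum g_i$ is Kähler for the complex structure $\bigoplus\epsilon_iJ_i$. Its Kähler form is $\omega^T=(2N+2)^{-1}\Omega_\epsilon$, and its Ricci tensor is $(2N+2)g^T$. Setting $\eta=\theta_\epsilon/(N+1)$, we have $g_\epsilon=\eta^2+g^T$ and $d\eta=2\omega^T$. So $g_\epsilon$ is Sasakian.

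By O'Neill's formulas, the Ricci curvature is $2N$ in the vertical direction and $(2N+2)-2=2N$ in the horizontal directions. The mixed terms vanish because $\omega^T$ is parallel. Thus $g_\epsilon$ is Einstein, as in [Ko].

The base is simply-connected, and the Euler class of $P_\epsilon$ takes the value $\pm1$ on a line in $B_1$. By the homotopy sequence of the bundle, $P_\epsilon$ is simply-connected. Corollary 1.5 now applies.

Finally, replace $A_i$ by $\bar A_i$ whenever $\epsilon_i=-1$. Then $P_\epsilon$ becomes the anticanonical circle bundle of the product associated with the new tuple. These circle bundles form a smooth proper family over the connected space of tuples, so they are all diffeomorphic. ∎

Taking $k=2$ and $d_2\ge2$ gives pairs in every odd dimension $n\ge9$. Taking all $d_i=2$ gives the families (ii) of the introduction.

**2.5 Remark.** The argument of Proposition 1.4 also applies to two different tuples. With Lemma 2.2, it shows that the isometry class of $M_\epsilon$ determines the sets $A_i$ up to order, conjugation and Möbius transformations. The metrics therefore depend on $2N$ effective real parameters. By 2.3, an open dense set of them have isospectral partners in the same family to which they are nowhere locally isometric.

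**2.6 Corollary.** *In dimension $9$ and in every dimension $n\ge11$, there are two closed, simply-connected Einstein manifolds which are isospectral on all forms and nowhere locally isometric.*

*Proof.* Take the $9$-dimensional pair from Theorem 2.4. For $n\ge11$, multiply both manifolds by the round sphere $S^{n-9}$ with the same Einstein constant. The spectra of a product are determined by those of its factors. The two products are not isometric, by uniqueness of the de Rham decomposition. As in Corollary 1.5, they are then nowhere locally isometric. ∎

## Section 3. Kähler–Einstein examples

We now use case (b) of Notation 1.1.

**3.1 Notation.** Let $k=2l$, and let $B_i=B(A_i)$ for an admissible tuple with all $d_i=3$. Put $c_i=\frac12$ for $i\le l$ and $c_i=-\frac12$ for $i>l$. Then $c_i[\omega_i]/2\pi=\pm H$ is integral, so the bundles $Q_i$ exist. For $-1\le x\le1$, set
$$v(x)=\prod_i(1+c_ix)^3=\Big(1-\frac{x^2}4\Big)^{3l},$$
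$$\varphi(x)=\frac4{3l+1}\left[\Big(1-\frac{x^2}4\Big)-\Big(\frac34\Big)^{3l+1}\Big(1-\frac{x^2}4\Big)^{-3l}\right].$$
The function $\varphi$ is even and strictly decreasing in $|x|$. It satisfies
$$(\varphi v)'=-2xv,\qquad\varphi(\pm1)=0,\qquad\varphi'(\pm1)=\mp2 .\tag{3.1}$$
On $(-1,1)\times P_\epsilon$, define
$$g_\epsilon=\frac{dx^2}{\varphi}+\varphi\,\theta_\epsilon^2+\sum_i(1+c_ix)\,g_i .$$
The endpoint conditions in (3.1) are exactly those under which the circles, of period $2\pi$, collapse smoothly. With $dt=dx/\sqrt\varphi$, we obtain a manifold $M_\epsilon$ of type (b), in which $h=\sqrt\varphi$ and $f_i^2=1+c_ix$.

**3.2 Theorem.** *The $2^{2l-1}$ manifolds $M_\epsilon$ of 3.1 with $\epsilon_1=1$ are closed, simply-connected Kähler–Einstein Fano manifolds of real dimension $12l+2$. They are isospectral on all forms and pairwise nowhere locally isometric.*

*Proof.* Give the base the complex structure $\bigoplus\epsilon_iJ_i$. For this structure $\Omega_\epsilon$ has type $(1,1)$, and $\omega_0=\sum\epsilon_i\omega_i$ is both the Kähler form and the Ricci form of $\sum g_i$. The metric $g_\epsilon$ is an instance of Calabi's construction, in the form given in [KS] and [HS]. It is Kähler, with Kähler form
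$$\omega=dx\wedge\theta_\epsilon+\sum_i(1+c_ix)\,\epsilon_i\omega_i=\omega_0+d(x\theta_\epsilon).$$
Since $d^cx=\varphi\,\theta_\epsilon$, where $dd^c=2\sqrt{-1}\,\partial\bar\partial$, its Ricci form is
$$\rho=\omega_0-\tfrac12\,dd^c\log(\varphi v)=\omega_0-\tfrac12\,d\Big(\frac{(\varphi v)'}{v}\,\theta_\epsilon\Big).$$
By (3.1), this equals $\omega_0+d(x\theta_\epsilon)=\omega$. Thus $M_\epsilon$ is Kähler–Einstein with positive Ricci curvature, and hence Fano.

As an $S^2$-bundle over a simply-connected base, $M_\epsilon$ is simply-connected. The function $h$ attains its maximum only at $x=0$, so hypothesis (3) of Proposition 1.4 holds. The theorem follows from Corollary 1.5. ∎
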